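\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,microtype}
\usepackage{hyperref}

\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\R}{\mathbb R}
\newcommand*{\C}{\mathbb C}
\newcommand*{\F}{\mathbb F}
\newcommand*{\Col}{\mathcal C}
\newcommand*{\Ind}{\mathcal K}
\newcommand*{\pr}{\mathrm{pr}}
\newcommand*{\reg}{\mathrm{reg}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Tr}{Tr}

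\begin{document}
\title{Subquadratic sums-of-squares formulas over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We write the product of two sums of \(n\) squares as a sum of at most
  \(8n^{2-\varepsilon}\) squares of bilinear forms with coefficients
  \(0,\pm1\), where \(\varepsilon>0\) is an absolute constant.  Thus the
  exponent in Hurwitz's composition problem is less than two over the
  integers, and hence over every commutative ring.  The signs come from a
  reciprocity law for additive characters in characteristic two.  We turn
  this law into an identity for a sparse set of monomials and then pack
  copies of that identity into a complete formula.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The complex numbers, the quaternions and the octonions express a product of
two sums of \(2\), \(4\) or \(8\) squares as a sum of the same number of
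squares.  Hurwitz~\cite{Hurwitz1898} showed that the list ends there.  He
asked for which \(r,s,N\) there is an identity
\begin{equation}
  \label{eq:formula}
  (x_1^2+\dotsb+x_r^2)(y_1^2+\dotsb+y_s^2)=f_1^2+\dotsb+f_N^2
\end{equation}
with forms \(f_1,\dotsc,f_N\) that are bilinear in \(x\) and~\(y\).  Let
\(r*_Rs\) be the least such~\(N\) if the coefficients are taken from a
commutative ring~\(R\).  The book~\cite{Shapiro} surveys the problem.

Expanding the product gives \(n*_\Z n\le n^2\).  The formulas of Hurwitz and
Radon~\cite{Hurwitz1923,Radon} come from Clifford algebras, that is, from
iterated skew-commutative tensor products.  They improve the bound to
\(O(n^2/\log n)\), and we know of no published upper bound of smaller order
over \(\Z\) or~\(\R\).  Hrube\v s, Wigderson and Yehudayoff connected the
growth of \(n*_\C n\) with the noncommutative circuit complexity of the
permanent~\cite{HWY2011}, and they proved that
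\(n*_\Z n=\Omega(n^{6/5})\)~\cite{HWY2013}.  Hrube\v s~\cite{Hrubes} then
obtained the upper bound \(O(n^{1.62})\) over~\(\C\) and over fields of
positive characteristic.  His construction needs \(-1\) to be a sum of
squares, and it leaves open whether a power of~\(n\) can be saved
over~\(\R\), let alone over~\(\Z\).  The choice of coefficients does matter
in Hurwitz's problem, as Zhang and Zhu~\cite{Zhang-Zhu} have shown.

We prove that a power can be saved over~\(\Z\).  There is \(\varepsilon>0\)
such that
\[
n*_\Z n\le 8n^{2-\varepsilon}\qquad\text{for all }n\ge1
\]
(see Theorem~\ref{the:main}).  An identity over~\(\Z\) holds over every
commutative ring, so the same bound follows in all cases.  Our
\(\varepsilon\) is effective but extremely small, and the true exponent
remains unknown.

Integer formulas are very rigid.  Each monomial \(x_iy_j\) occurs in exactly
one of the forms, with coefficient~\(\pm1\).  So we must split the \(n^2\)
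monomials into signed classes of average size at least a power of~\(n\), in
such a way that all mixed terms cancel in pairs.  This takes three steps.

The first step provides the signs.  Let \(K\) be a finite field of
characteristic two and let \(\gamma\in K\) have trace~\(1\).  The equation
\[
u_2v_1^2+u_1^2v_2=\gamma u_1v_1
\]
is additive in \(u\in K^2\) and in \(v\in K^2\).  On its solutions with
\(u_1v_1\neq0\), the characters \(v\mapsto(-1)^{\Tr(u_2v_1/u_1)}\) and
\(u\mapsto(-1)^{\Tr(v_2u_1/v_1)}\) always take opposite values.  This
relation replaces the anticommutation relation of a Clifford algebra.  It
supplies \(\abs{K}-1\) sign changes at the cost of \(O(\log\abs{K})\) bits.

The second step assigns monomials to the vectors \(u\) and~\(v\).  We run
many copies of a fixed finite construction in parallel, driven by the
coordinates of error-correcting codes.  The result is an identity with large
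classes that involves only a small fraction of the monomials \(x_iy_j\).

The third step fills the remaining space with further copies of this
identity.  The copies must be disjoint, and they may miss only a fraction
\(n^{-\varepsilon}\) of the monomials.  For this we arrange that almost all
monomials of a copy belong to vectors~\(u\) in a fixed affine hyperplane.
These tile exactly.  The other monomials are so rare that we can send them
to an atypical part of the space and label them there by the copy they come
from.

Integer formulas are usually studied through the consistently signed
intercalate matrices of Yuzvinsky~\cite{Yuzvinsky} and Yiu~\cite{Yiu}.  Our
variables are indexed by an elementary Abelian \(2\)-group, as in the work
of Yuzvinsky and in the twisted group algebras of Lenzhen, Morier-Genoud and
Ovsienko~\cite{LMO}.  The difference is that we split the monomials of one
degree into many classes, along a subgroup that varies with the degree.  The
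third step uses a variant of Wilson's lifting construction for
designs~\cite{Wilson1974,Wilson1976}.  The general theorems on graph
decompositions do not give the polynomial bounds that we need, so we apply
this lifting only to objects of bounded size.

\section{Preliminaries}
\label{sec:preliminaries}

Vector spaces are over~\(\F_2\) unless we name another field.  We write
\(\Tr\) for the trace from a finite field of characteristic two to~\(\F_2\).
A \emph{character} of a vector space is a homomorphism to \(\{\pm1\}\).

\subsection{Partial formulas}

Let \(I\) be a finite set.  We call the elements of \(I\times I\)
\emph{cells}.

\begin{definition}
  A \emph{partial formula} of length~\(N\) on \(P\subseteq I\times I\) is an
  identity
  \[
  \sum_{(i,j)\in P}x_i^2y_j^2=f_1^2+\dotsb+f_N^2
  \]
  with bilinear forms \(f_1,\dotsc,f_N\) over~\(\Z\).
\end{definition}

Partial formulas on disjoint sets of cells may be added, and a single cell
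has a partial formula of length one.  If \(r,s\ge n\), then we may split the
variables into blocks of at most~\(n\) and get
\begin{equation}
  \label{eq:blocks}
  r*_\Z s\le\lceil r/n\rceil\,\lceil s/n\rceil\,(n*_\Z n)
  \le 4rs\,\frac{n*_\Z n}{n^2}.
\end{equation}

\subsection{Words and codes}

Let \(t\ge1\) and \(0<\theta<1\).  Over an alphabet with \(A\) letters, the
number of words of length~\(t\) that differ from a given word in at most
\(\theta t\) places is at most
\begin{equation}
  \label{eq:ball}
  2^tA^{\theta t}.
\end{equation}
If \(X\) is a binomial random variable with parameters \(t\) and~\(\eta\),
then Chernoff's inequality \cite[Theorem~2.1]{JLR} gives
\begin{equation}
  \label{eq:Chernoff}
  \operatorname{Prob}(X>2\eta t)\le e^{-\eta t/3}.
\end{equation}

The codes that we need come from the usual Gilbert--Varshamov argument.

\begin{lemma}
  \label{lem:codes}
  Let \(G\) and~\(D\) be vector spaces with \(\dim G=80t\) and
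  \(\theta\dim D>81\).  There is a linear map \(G\to D^t\) such that the
  image of each non-zero vector has fewer than \(\theta t\) zero
  coordinates.
\end{lemma}

\begin{proof}
  A random linear map sends a given non-zero vector to a uniformly random
  word.  This word has at least \(\theta t\) zeros with probability at most
  \(2^t\abs{D}^{-\theta t}<2^{-80t}\).  There are fewer than \(2^{80t}\)
  non-zero vectors.
\end{proof}

\section{Twisted systems}
\label{sec:twisted}

In this section, we isolate the cancellation behind our formulas and prove
the reciprocity law that provides the signs.

Let \(V\) be a finite vector space.  The \emph{colour} of a cell
\((i,j)\in V\times V\) is \(i+j\).

\begin{definition}
  \label{def:twisted}
  A \emph{twisted system} in~\(V\) consists of a subset
  \(\Col\subseteq V\) and, for each \(c\in\Col\), a subspace
  \(U_c\subseteq V\) with a character~\(\chi_c\), such that
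  \begin{equation}
    \label{eq:twisted}
    c+d\in\Col,\qquad d\in U_{c+d},\qquad \chi_c(d)\chi_{c+d}(d)=-1
  \end{equation}
  for all \(c\in\Col\) and all non-zero \(d\in U_c\).
\end{definition}

\begin{proposition}
  \label{pro:partial}
  A twisted system yields a partial formula of length
  \(\sum_{c\in\Col}\abs{V}/\abs{U_c}\) on the set of cells with colour
  in~\(\Col\).
\end{proposition}

\begin{proof}
  For each \(c\in\Col\), let \(i\) run through representatives for
  \(V/U_c\) and put
  \[
  f_{c,i}\defeq\sum_{d\in U_c}\chi_c(d)\,x_{i+d}\,y_{i+c+d}.
  \]
  Since \(\chi_c\) is a character,
  \[
  \sum_{c,i}f_{c,i}^2
  =\sum_{c\in\Col}\sum_{i\in V}\sum_{d\in U_c}
  \chi_c(d)\,x_ix_{i+d}\,y_{i+c}y_{i+c+d}.
  \]
  If \(d\neq0\), then the terms for \((c,i,d)\) and \((c+d,i,d)\) contain
  the same monomial.  Both occur, with opposite signs,
  by~\eqref{eq:twisted}.  The terms with \(d=0\) add up to
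  \(\sum_{i+j\in\Col}x_i^2y_j^2\).
\end{proof}

\begin{example}
  Let \(\Col=U_c=V=\F_8\) and \(\chi_c(d)\defeq(-1)^{\Tr(c^6d)}\).  If
  \(d\neq0\), then
  \[
  \bigl(c^6+(c+d)^6\bigr)d=1+c^2d^5+(c^2d^5)^2
  \]
  has trace~\(1\).  So we get an eight-square identity.  Hurwitz's theorem
  rules out larger examples with \(\Col=U_c=V\).
\end{example}

\subsection{A reciprocity law}
\label{sec:reciprocity}

Let \(K\) be a finite field of characteristic two and fix \(\gamma\in K\)
with \(\Tr\gamma=1\).  Let \(G\defeq K^2\) and
\(G^\times\defeq\{u\in G:u_1\neq0\}\).  For \(u\in G^\times\), define
\begin{align*}
  X_u&\defeq\{v\in G:u_2v_1^2+u_1^2v_2=\gamma u_1v_1\},\\
  \psi_u(v)&\defeq(-1)^{\Tr(u_2v_1/u_1)}.
\end{align*}

\begin{lemma}
  \label{lem:reciprocity}
  The set \(X_u\) is a subspace of~\(G\) with \(\abs{K}\) elements, and
  \(\psi_u\) is a character.  If \(v\in X_u\) is non-zero, then
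  \(v\in G^\times\), \(u\in X_v\) and \(\psi_u(v)\psi_v(u)=-1\).
\end{lemma}

\begin{proof}
  The defining equation is additive in~\(v\) because squaring is additive.
  It determines \(v_2\) from~\(v_1\), and \(v_1=0\) forces \(v_2=0\).  It is
  also symmetric in \(u\) and~\(v\).  Dividing it by \(u_1v_1\) gives
  \[
  \frac{u_2v_1}{u_1}+\frac{v_2u_1}{v_1}=\gamma.
  \]
  Now take the trace.
\end{proof}

This is not yet a twisted system: the subspace~\(X_u\) consists of the
neighbours of~\(u\), whereas \(U_c\) has to consist of the differences
between~\(c\) and its neighbours.  The next section removes this defect.

\section{Twisted systems with large subspaces}
\label{sec:construction}

From now on, \(F\) is the field with \(2^{2^{20}}\) elements and
\(\eta\defeq2^{-13}\).  The size of~\(F\) only has to be a large enough
constant.

\subsection{The local relations}
\label{sec:local}

The following lemma describes one coordinate of the construction.  A state
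in~\(Z_a\) records the value~\(a\).  The parameter~\(b\) is never recorded;
it only has to be non-zero for the record to be reliable.

\begin{lemma}
  \label{lem:local}
  There are a finite vector space~\(E\), a subspace \(E_0\subseteq E\) of
  index~\(2^{20}\), disjoint subsets \(Z_a\subseteq E\) for \(a\in F\), all
  of the same size \(N_0>0\), and relations \(\sim_{a,b}\) on~\(E\) for
  \(a,b\in F\), with the following properties.
  \begin{enumerate}
  \item Let \(z\sim_{a,b}z'\).  If \(b\neq0\), then \(z\in Z_a\) and
    \(z'\in Z_0\).  If \(b=0\), then \(z=z'\), and \(z\in Z_a\) unless
    \(a=0\).
  \item For fixed \(a\) and~\(z\), the set
    \(\{(b,z+z'):z\sim_{a,b}z'\}\) is empty or is the graph of an additive
    map defined on a subspace of~\(F\).  If \(z\in Z_a\), then this map is
    defined on all of~\(F\).
  \item For fixed \(b\) and~\(z'\), the set
    \(\{(a,z+z'):z\sim_{a,b}z'\}\) is empty or is the graph of an additive
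    map defined on a subspace of~\(F\).  If \(b\neq0\) and \(z'\in Z_0\),
    then this map is defined on all of~\(F\).
  \item If \(\Tr a=1\), then \(Z_a\subseteq E_0\).  If \(\Tr a=0\), then
    \(\abs{Z_a\cap E_0}\le2^{-20}N_0\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let \(\nu\defeq\abs{F}/2\) and \(M\defeq F^{3\nu+1}\), and fix a non-zero
  vector \(e\in M\).  Let \(M^F\) be the space of families
  \(p=(p_\alpha)_{\alpha\in F}\) in~\(M\), and let
  \(\mathbf e\in M^F\) be the constant family~\(e\).  For \(a\in F\), put
  \[
  S_a\defeq\{\alpha\in F:\Tr(\alpha a)=1\}.
  \]
  If \(a\neq0\), then \(S_a\) has \(\nu\) elements and determines~\(a\).
  Let \(p|_a\) be the family that agrees with~\(p\) on~\(S_a\) and vanishes
  elsewhere.  The map \(a\mapsto p|_a\) is additive because the
  characteristic is two.  Define
  \[
  H\colon M^F\to M^\nu,\qquad
  (Hp)_j\defeq\sum_{\alpha\in F}\alpha^jp_\alpha\quad\text{for }0\le j<\nu.
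  \]
  If \(a\neq0\), then the restriction~\(H_a\) of~\(H\) to the families
  supported in~\(S_a\) is given by a Vandermonde matrix, so it is
  invertible.

  Let \(E\defeq M^F\times M^F\).  An element \((p,p')\) has \(4\nu\) entries
  in~\(M\).  For \(a\neq0\), let \(Z_a\) consist of those \((p,p')\) for
  which there is \(r\in F\setminus\{0\}\) with \(p_\alpha=re\) for all
  \(\alpha\in S_a\), and for which the other \(3\nu\) entries together
  with~\(e\) form an \(F\)-basis of~\(M\).  Let \(Z_0\) consist of those
  \((p,p')\) for which there is \(h\in F\setminus\{0\}\) with
  \(p'_\alpha=0\) for all \(\alpha\in S_h\), and for which the other
  \(3\nu\) entries together with~\(e\) form an \(F\)-basis of~\(M\).  The
  positions of the entries that lie in~\(Fe\) show that these sets are
  disjoint and that \(r\) and~\(h\) are determined by \((p,p')\).  Each set
  has \(\abs{F}-1\) times as many elements as there are ordered completions
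  of~\(e\) to a basis.

  For \(z=(p,p')\in Z_a\) with \(a\neq0\) and parameter~\(r\), define the
  additive map
  \[
  A_z\colon F\to E,\qquad
  A_z(b)\defeq\bigl(H_a^{-1}H(p'|_{b/r}),\ p'|_{b/r}\bigr).
  \]
  For \(z'=(o,o')\in Z_0\) with parameter~\(h\) and for \(b\neq0\), put
  \(r\defeq b/h\) and define the additive map
  \[
  B_{b,z'}\colon F\to E,\qquad
  B_{b,z'}(a)\defeq
  \bigl((o+r\mathbf e)|_a,\ H_h^{-1}H((o+r\mathbf e)|_a)\bigr).
  \]

  Let \(a,b\neq0\).  We claim that \(z\mapsto z+A_z(b)\) and
  \(z'\mapsto z'+B_{b,z'}(a)\) are mutually inverse bijections between
  \(Z_a\) and~\(Z_0\).  The first map clears the entries of~\(p'\) on
  \(S_{b/r}\).  It adds the transform of these entries by an invertible
  matrix over~\(F\) to the entries~\(re\) of~\(p\) on~\(S_a\).  This
  preserves the basis condition, so we land in~\(Z_0\), with parameter
  \(h=b/r\).  Similarly, the second map lands in~\(Z_a\), with parameter
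  \(r=b/h\).  In both cases, the increment is a pair \((w,w')\) with \(w\)
  supported in~\(S_a\), \(w'\) supported in~\(S_h\) and \(Hw=Hw'\).  For a
  state~\(z\) and a state~\(z'\) related by either map, we have
  \(w=(o+r\mathbf e)|_a\) and \(w'=p'|_h\).  Hence
  \(A_z(b)=(w,w')=B_{b,z'}(a)\), which proves the claim.

  Now let \(z\sim_{a,b}z'\) mean that one of the following holds:
  \begin{itemize}
  \item \(b\neq0\), \(z'\in Z_0\) and \(z=z'+B_{b,z'}(a)\);
  \item \(b=0\) and \(z=z'\in Z_{a'}\) for some \(a'\in F\) with
    \(a\in\{0,a'\}\).
  \end{itemize}
  Then (1) holds.  If the set in~(2) is non-empty, then it is the graph
  of~\(A_z\) for \(a\neq0\); it is \(F\times\{0\}\) for \(a=0\) and
  \(z\in Z_0\); and it is \(\{(0,0)\}\) otherwise.  If the set in~(3) is
  non-empty, then it is the graph of~\(B_{b,z'}\) for \(b\neq0\), and it is
  \(\{0,a'\}\times\{0\}\) for \(b=0\) and \(z'\in Z_{a'}\).  This gives (2)
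  and~(3).

  Finally, let \(M_0\subseteq M\) be an \(\F_2\)-subspace of
  index~\(2^{20}\) that contains~\(Fe\), and let \(E_0\) consist of the
  pairs \((p,p')\) with \(p_1\in M_0\).  If \(\Tr a=1\), then \(1\in S_a\),
  so that \(p_1\in Fe\) on~\(Z_a\).  If \(\Tr a=0\), then \(p_1\) is one of
  the basis entries.  The \(F\)-linear automorphisms of~\(M\) that
  fix~\(e\) preserve~\(Z_a\) and act transitively on \(M\setminus Fe\).
  Hence \(p_1\) is uniformly distributed on \(M\setminus Fe\), and it lies
  in~\(M_0\) with probability
  \((\abs{M_0}-\abs{F})/(\abs{M}-\abs{F})\le2^{-20}\).
\end{proof}

\subsection{Running the local relations in parallel}
\label{sec:parallel}

Fix \(a_0\in F\) with \(\Tr a_0=1\) and a subspace \(D\subseteq F\) of
dimension~\(200\) on which the trace vanishes.  Let \(V\defeq E\times E\) and
\[
Z\defeq\Bigl(\bigcup_{a\in D\cup(a_0+D)}Z_a\cap E_0\Bigr)\times
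\Bigl(\bigcup_{g\in D}Z_g\Bigr)\subseteq V.
\]
For \(g\in D\), define the sets of \emph{principal} and \emph{regular}
states
\begin{align*}
  Z^\pr_g&\defeq Z_{a_0+g}\times Z_0,\\
  Z^\reg_g&\defeq\bigl((Z_g\cap E_0)\times Z_0\bigr)\cup
  \bigl((Z_0\cap E_0)\times Z_g\bigr).
\end{align*}
These are pairwise disjoint subsets of~\(Z\).  Lemma~\ref{lem:local}(4) gives
\begin{equation}
  \label{eq:sizes}
  \abs{Z^\pr_g}=N_0^2,\qquad
  \abs{Z^\reg_g}\le2^{-19}N_0^2,\qquad
  \abs{Z}\le2\abs{D}^2N_0^2.
\end{equation}
All the objects so far are fixed once and for all.

Now let \(t\ge1\).  Let \(K\) be the field with \(2^{40t}\) elements and use
the notation of Section~\ref{sec:reciprocity}, so that \(\dim G=80t\).  Let
\(F_0\subseteq F\) be the kernel of the trace.  Since \(200/2>81\) and
\(\eta(2^{20}-1)>81\), Lemma~\ref{lem:codes} provides linear maps
\[
\sigma\colon G\to D^t,\qquad \rho\colon G\to F_0^t
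\]
such that, for \(u\neq0\), the word \(\sigma(u)\) has fewer than \(t/2\)
zeros and the word \(\rho(u)\) has fewer than \(\eta t\) zeros.  For
\(u\in G\) and \(1\le m\le t\), put
\[
\pi(u)\defeq\Tr u_1,\qquad
a_m(u)\defeq\pi(u)a_0+\sigma_m(u),\qquad
b_m(u)\defeq\pi(u)a_0+\rho_m(u).
\]
These maps are additive.  If \(u\neq0\), then \(b_m(u)=0\) for fewer than
\(\eta t\) indices~\(m\).  If \(\pi(u)=1\), then no \(a_m(u)\) and no
\(b_m(u)\) vanishes.

We call \(c\in V^t\) a \emph{principal colour} if there is \(u\in G\) with
\(\pi(u)=1\) and \(c_m\in Z^\pr_{\sigma_m(u)}\) for all~\(m\).

\begin{theorem}
  \label{the:system}
  There is a twisted system \((\Col,U_c,\chi_c)\) in~\(V^t\) with
  \(\Col\subseteq Z^t\) and the following properties.
  \begin{enumerate}
  \item Each principal colour~\(c\) belongs to~\(\Col\) and satisfies
    \(\abs{U_c}\ge2^{20t}\).
  \item If \(c\in\Col\) is not principal, then there is \(w\in G\) such that
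    \(c_m\in Z^\reg_{\sigma_m(w)}\) for all but at most \(2\eta t\)
    indices~\(m\).
  \end{enumerate}
\end{theorem}

We prove this by building a bipartite graph.  Its left and right vertex sets
are two copies of \(G^\times\times Z^t\).  We call \(u\) the \emph{type}
and \(c\) the \emph{colour} of a vertex \((u,c)\), and we write
\(c_m=(c_m^1,c_m^2)\) with \(c_m^1,c_m^2\in E\).  A left vertex \((u,c)\) and
a right vertex \((v,\tilde c)\) are joined if \(v\in X_u\) and
\begin{equation}
  \label{eq:edge}
  c_m^1\sim_{a_m(u),\,b_m(v)}\tilde c_m^1,\qquad
  \tilde c_m^2\sim_{\sigma_m(v),\,b_m(u)}c_m^2
  \qquad\text{for all }m.
\end{equation}
Thus the first components record the type of the left vertex, and the second
components record the type of the right vertex.  Indeed, we have
\(b_m(u)\neq0\) and \(b_m(v)\neq0\) for all but at most \(2\eta t\)
indices~\(m\), and for these Lemma~\ref{lem:local}(1) gives
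\begin{equation}
  \label{eq:record}
  c_m\in Z_{a_m(u)}\times Z_0,\qquad
  \tilde c_m\in Z_0\times Z_{\sigma_m(v)}.
\end{equation}

\begin{lemma}
  \label{lem:distinct}
  Distinct non-isolated vertices have distinct colours.
\end{lemma}

\begin{proof}
  Suppose that two non-isolated vertices of types \(w\) and~\(w'\) have the
  same colour.  There are at least \((1-4\eta)t>t/2\) indices~\(m\) at which
  both satisfy their part of~\eqref{eq:record}.  If both are left vertices,
  then \(a_m(w)=a_m(w')\) and hence \(\sigma_m(w)=\sigma_m(w')\) at these
  indices.  The same conclusion holds if both are right vertices.  So
  \(w=w'\) by the choice of~\(\sigma\), and the vertices are equal.  If one
  is a left vertex and the other is a right vertex of type~\(w'\), then
  \(\sigma_m(w')=0\) at these indices.  This forces \(w'=0\), which is not a
  type.
\end{proof}

\begin{lemma}
  \label{lem:star}
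  Let \((u,c)\) be a non-isolated vertex on either side.  There are a
  subspace \(W\subseteq X_u\) and an injective additive map
  \(d\colon W\to V^t\) such that the neighbours of \((u,c)\) are exactly the
  vertices \((v,c+d(v))\) on the other side with \(v\in W\setminus\{0\}\).
\end{lemma}

\begin{proof}
  Fix the vertex and regard~\eqref{eq:edge} as \(2t\) conditions on the
  type~\(v\) and the colour of a neighbour.  They have a solution by
  assumption.  By Lemma~\ref{lem:local}(2) and~(3), each of them says that
  some additive function of~\(v\) lies in a given subspace of~\(F\), and
  that one component of the difference of the colours is a given additive
  function of~\(v\).  So the solutions with \(v\in X_u\) form the graph of
  an additive map~\(d\) on a subspace of~\(X_u\).

  We also need \(c+d(v)\in Z^t\).  By Lemma~\ref{lem:local}(1), each
  component of \(c+d(v)\) either equals that of~\(c\) or lies in one of the
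  sets~\(Z_a\) that are allowed in the definition of~\(Z\).  Therefore, the
  only remaining requirement is
  \begin{equation}
    \label{eq:restriction}
    d(v)_m^1\in E_0\qquad\text{for all }m.
  \end{equation}
  This cuts out a subspace~\(W\).  Its non-zero elements are types by
  Lemma~\ref{lem:reciprocity}.  They satisfy \(d(v)\neq0\) because adjacent
  vertices have different colours by Lemma~\ref{lem:distinct}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:system}}]
  Let \(\Col\) be the set of colours of the non-isolated vertices.  By
  Lemma~\ref{lem:distinct}, each \(c\in\Col\) comes from exactly one such
  vertex \((u,c)\).  With \(W\) and~\(d\) as in Lemma~\ref{lem:star}, put
  \[
  U_c\defeq d(W),\qquad \chi_c(d(v))\defeq\psi_u(v).
  \]
  Let \(v\in W\) be non-zero.  Then \(\tilde c\defeq c+d(v)\) is the colour
  of a neighbour of type~\(v\), so \(\tilde c\in\Col\).  That vertex has the
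  neighbour \((u,c)\) in turn.  Hence \(d(v)\in U_{\tilde c}\) and
  \(\chi_{\tilde c}(d(v))=\psi_v(u)\).  Now
  Lemma~\ref{lem:reciprocity} gives~\eqref{eq:twisted}.

  Let \(c\) be a principal colour for the vector~\(u\).  Then
  \(u\in G^\times\) because \(\Tr u_1=1\).  Consider the left vertex
  \((u,c)\).  We have \(c_m^1\in Z_{a_m(u)}\), \(c_m^2\in Z_0\) and
  \(b_m(u)\neq0\) for all~\(m\).  So the maps in Lemma~\ref{lem:local}(2)
  and~(3) are defined on all of~\(F\), and~\eqref{eq:edge} has a solution
  for each \(v\in X_u\).  The conditions~\eqref{eq:restriction} define a
  subspace of index at most \(2^{20t}\) in~\(X_u\).  Hence the vertex is not
  isolated and \(\abs{U_c}\ge2^{40t-20t}\).  This proves~(1).

  Conversely, let \((u,c)\) be a non-isolated left vertex with \(\pi(u)=1\).
  Since \(a_m(u)\neq0\) and \(b_m(u)\neq0\) for all~\(m\),
  Lemma~\ref{lem:local}(1) shows that \(c\) is principal.  So a
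  non-principal colour in~\(\Col\) belongs to a right vertex, or to a left
  vertex with \(\pi(u)=0\) and hence \(a_m(u)=\sigma_m(u)\).  In both cases,
  (2) follows from~\eqref{eq:record}.
\end{proof}

\section{Packing copies of a twisted system}
\label{sec:packing}

The partial formula from Theorem~\ref{the:system} has large classes, but it
covers very few cells.  We first show that we may relabel the colours in
each coordinate by an arbitrary map to a fixed alphabet.  Then we choose the
relabellings so that the resulting copies are disjoint and cover almost
everything.

\subsection{Relabelling colours}
\label{sec:relabelling}

The next lemma adapts Wilson's linear algebraic lifting of
designs~\cite{Wilson1974}.  For our purpose, the map~\(\beta\) must be
independent of~\(\varphi\).

\begin{lemma}
  \label{lem:lifting}
  Let \(V\) be a finite vector space and \(\Sigma\) a finite set with
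  \(\abs{\Sigma}\ge2\).  There are a finite set~\(I\) and a map
  \(\beta\colon I\times I\to\Sigma\), whose fibres all have the same size,
  with the following property.  For each map \(\varphi\colon V\to\Sigma\),
  there is a finite family~\(\Theta_\varphi\) of pairs
  \((\vartheta,\vartheta')\) of injections \(V\to I\) such that, for each
  \(z\in V\), the map
  \[
  \Theta_\varphi\times V\to I\times I,\qquad
  ((\vartheta,\vartheta'),i)\mapsto(\vartheta(i),\vartheta'(i+z)),
  \]
  is a bijection onto \(\beta^{-1}(\varphi(z))\).
\end{lemma}

\begin{proof}
  Let \(R\) be a product of large enough finite fields, one for each prime
  divisor of~\(\abs{\Sigma}\).  Then there is a map \(\iota\colon V\to R\)
  such that \(\iota(i)-\iota(j)\) is invertible for \(i\neq j\), and the
  additive group of~\(R\) has a quotient of order~\(\abs{\Sigma}\).  We
  identify~\(\Sigma\) with this quotient and let \(\tau\colon R\to\Sigma\)
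  be the quotient map.  Put
  \[
  I\defeq V\times R^V,\qquad
  \beta\bigl((i,f),(j,g)\bigr)\defeq\tau\bigl(f(i+j)+g(i+j)\bigr).
  \]
  The fibres of~\(\beta\) have the same size.

  Lift~\(\varphi\) to a map \(\tilde\varphi\colon V\to R\).  The
  family~\(\Theta_\varphi\) is indexed by \(r\in V\), \(k\in\ker\tau\) and
  \(h,\mu\in R^V\) with \(\sum_{w\in V}\mu(w)=0\).  For these parameters,
  let \(\vartheta(i)\defeq(i,f_i)\) and \(\vartheta'(j)\defeq(j+r,g_j)\),
  where
  \begin{align*}
    f_i(w)&\defeq h(w)+\mu(w)\iota(i),\\
    g_j(w)&\defeq\tilde\varphi(w+r)+k-h(w)-\mu(w)\iota(j+w+r).
  \end{align*}
  The first coordinates show that both maps are injective.  Let \(j=i+z\)
  and \(w_0\defeq z+r\).  Then
  \begin{equation}
    \label{eq:lifting}
    f_i(w)+g_j(w)=\tilde\varphi(w+r)+k
    +\mu(w)\bigl(\iota(i)-\iota(i+w+w_0)\bigr).
  \end{equation}
  For \(w=w_0\), the right hand side is \(\tilde\varphi(z)+k\).  So
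  \(\beta(\vartheta(i),\vartheta'(j))=\varphi(z)\).

  Conversely, let \(((i,f),(j',g))\in\beta^{-1}(\varphi(z))\).  We solve for
  the parameters one by one.  The first coordinates determine \(i\) and
  \(r=i+j'+z\), so that \(w_0=i+j'\).  Equation~\eqref{eq:lifting} at~\(w_0\)
  determines~\(k\), which lies in \(\ker\tau\) by assumption.  The same
  equation at \(w\neq w_0\) determines \(\mu(w)\) because the last factor is
  invertible.  The condition \(\sum\mu(w)=0\) determines \(\mu(w_0)\), and
  \(f=f_i\) determines~\(h\).  Thus there is exactly one solution.
\end{proof}

\subsection{Choosing the labels}
\label{sec:labels}

We return to the notation of Section~\ref{sec:parallel}.  Let \(L\) be a set
with \(2\abs{D}=2^{201}\) elements and let \(L_0\subseteq L\) have
\(\eta\abs{L}\) elements.  Let \(\Xi\defeq\{1,\dotsc,N_0^2\}\) and
\[
\Sigma\defeq D\times\Xi\times L,\qquad
\Sigma_0\defeq D\times\Xi\times L_0.
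\]
These sets do not depend on~\(t\).

\begin{proposition}
  \label{pro:labels}
  Let \(\Col\) be as in Theorem~\textup{\ref{the:system}}.  There are a
  finite set~\(\Ind\) and maps \(\varphi_{\kappa,m}\colon V\to\Sigma\) for
  \(\kappa\in\Ind\) and \(1\le m\le t\) such that the map
  \[
  \Phi\colon\Ind\times\Col\to\Sigma^t,\qquad
  \Phi(\kappa,c)\defeq\bigl(\varphi_{\kappa,m}(c_m)\bigr)_{m=1}^t,
  \]
  has the following properties:
  \begin{enumerate}
  \item \(\Phi\) is injective;
  \item the words \(\Phi(\kappa,c)\) with principal~\(c\) make up a
    proportion of at least \(1-e^{-\eta t/3}\) of~\(\Sigma^t\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let \(\Omega\) be a complement of the subspace \(\sigma(\ker\pi)\)
  in~\(D^t\).  Let \(\Ind\) be the set of pairs \(\kappa=(\omega,\ell)\),
  where \(\omega\in\Omega\) and \(\ell\in L^t\) has at most \(2\eta t\)
  letters in~\(L_0\).

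  First we attach a check word to each~\(\kappa\).  Put
  \(\theta\defeq8\eta=2^{-10}\).  We call two distinct elements
  \((\omega,\ell)\) and \((\omega',\ell')\) of~\(\Ind\) \emph{close} if
  \(\ell\) and~\(\ell'\) differ in at most \(\theta t\) places and
  \(\omega+\omega'\) differs from some word in \(\sigma(G)\) in at most
  \(\theta t\) places.  The space \(\sigma(G)\) consists of two cosets of
  \(\sigma(\ker\pi)\), and each coset of \(\sigma(\ker\pi)\) in~\(D^t\)
  meets~\(\Omega\) once.  So~\eqref{eq:ball} shows that each element is
  close to at most \(2\cdot4^t(\abs{D}\,\abs{L})^{\theta t}\) others.  Let
  \(\Lambda\) be an alphabet with \(64\) letters.  We have
  \[
  2\cdot4^t(\abs{D}\,\abs{L})^{\theta t}\cdot2^t\abs{\Lambda}^{\theta t}
  =2\cdot8^t\cdot2^{407\theta t}\le2\cdot16^t<\abs{\Lambda}^t.
  \]
  Hence we may choose words \(\lambda(\kappa)\in\Lambda^t\) one after the
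  other so that \(\lambda(\kappa)\) and~\(\lambda(\kappa')\) differ in more
  than \(\theta t\) places whenever \(\kappa\) and~\(\kappa'\) are close.

  Next we define the maps~\(\varphi_{\kappa,m}\).  Let
  \(\Xi'\defeq\{1,\dotsc,\lfloor2^{-19}N_0^2\rfloor\}\).
  By~\eqref{eq:sizes}, we may number each set \(Z^\pr_g\) bijectively
  by~\(\Xi\) and each set \(Z^\reg_g\) injectively by~\(\Xi'\).  We write
  \(\xi(z)\) for the number of a state~\(z\).  Since
  \(2^{-19}\abs{\Lambda}=\eta\), there is an injection
  \[
  J\colon D\times\Xi'\times L\times\Lambda\to\Sigma_0.
  \]
  For \(\kappa=(\omega,\ell)\) and \(g\in D\), put
  \begin{alignat}{2}
    \label{eq:label_principal}
    \varphi_{\kappa,m}(z)&\defeq(g+\omega_m,\xi(z),\ell_m)
    &\qquad&\text{if }z\in Z^\pr_g,\\
    \label{eq:label_regular}
    \varphi_{\kappa,m}(z)&\defeq
    J\bigl(g+\omega_m,\xi(z),\ell_m,\lambda(\kappa)_m\bigr)
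    &\qquad&\text{if }z\in Z^\reg_g\text{ and }\ell_m\notin L_0.
  \end{alignat}
  This partial map is injective: if \(\ell_m\notin L_0\), then the values
  in~\eqref{eq:label_principal} lie outside~\(\Sigma_0\).  Since
  \(\abs{Z}\le\abs{\Sigma}\) by~\eqref{eq:sizes}, we may extend it to an
  injection on~\(Z\).  We extend it further to~\(V\) in any way.

  Let \(c\) be a principal colour for the vector~\(u\).  Then
  \begin{equation}
    \label{eq:principal_word}
    \Phi(\kappa,c)=\bigl(\sigma(u)+\omega,\ (\xi(c_m))_m,\ \ell\bigr)
    \in D^t\times\Xi^t\times L^t.
  \end{equation}
  The map \((u,\omega)\mapsto\sigma(u)+\omega\) is a bijection from
  \(\pi^{-1}(1)\times\Omega\) onto~\(D^t\).  So~\(\Phi\) maps the pairs with
  principal~\(c\) bijectively onto the words with at most \(2\eta t\)
  letters in~\(\Sigma_0\).  Now (2) follows from~\eqref{eq:Chernoff}.

  It remains to prove~(1).  Let \(c\in\Col\) be non-principal and let \(w\)
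  be as in Theorem~\ref{the:system}(2).  For all but at most \(4\eta t\)
  indices~\(m\), we have \(c_m\in Z^\reg_{\sigma_m(w)}\) and
  \(\ell_m\notin L_0\), so that
  \begin{equation}
    \label{eq:regular_word}
    \Phi(\kappa,c)_m
    =J\bigl(\sigma_m(w)+\omega_m,\xi(c_m),\ell_m,\lambda(\kappa)_m\bigr).
  \end{equation}
  Thus \(\Phi(\kappa,c)\) has at least \((1-4\eta)t>2\eta t\) letters
  in~\(\Sigma_0\), and it is not of the form~\eqref{eq:principal_word}.

  Finally, suppose that \(\Phi(\kappa,c)=\Phi(\kappa',c')\) with
  non-principal \(c\) and~\(c'\).  Mark the data for \((\kappa',c')\) with a
  prime.  Equation~\eqref{eq:regular_word} applies to both pairs at all but
  at most \(\theta t\) indices.  Since \(J\) is injective, these indices
  satisfy
  \[
  \omega_m+\omega'_m=\sigma_m(w+w'),\qquad
  \ell_m=\ell'_m,\qquad
  \lambda(\kappa)_m=\lambda(\kappa')_m.
  \]
  If \(\kappa\neq\kappa'\), then the first two equations say that \(\kappa\)
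  and~\(\kappa'\) are close, and the third contradicts the choice of the
  check words.  So \(\kappa=\kappa'\).  Then \(c=c'\) because each
  \(\varphi_{\kappa,m}\) is injective on~\(Z\).
\end{proof}

\section{The composition formulas}
\label{sec:formulas}

We now put the pieces together.

\begin{theorem}
  \label{the:main}
  There is an absolute constant \(\varepsilon>0\) such that
  \[
  r*_\Z s\le\frac{8rs}{\min(r,s)^\varepsilon}
  \qquad\text{for all }r,s\ge1.
  \]
  In particular, \(n*_\Z n\le8n^{2-\varepsilon}\).
\end{theorem}

\begin{proof}
  Apply Lemma~\ref{lem:lifting} to the space~\(V\) of
  Section~\ref{sec:parallel} and the alphabet~\(\Sigma\) of
  Section~\ref{sec:labels}.  The resulting \(I\) and~\(\beta\) do not depend
  on~\(t\).  Let \(t\ge1\) and \(n\defeq\abs{I}^t\).  Applying~\(\beta\) in
  each coordinate gives a map \(I^t\times I^t\to\Sigma^t\).  We call its
  fibres \emph{blocks}.  Each block has \(n^2/\abs{\Sigma}^t\) cells.

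  Theorem~\ref{the:system} and Proposition~\ref{pro:partial} give a partial
  formula on the cells of \(V^t\times V^t\) with colour in~\(\Col\).  For
  each \(\kappa\in\Ind\) and each choice of pairs
  \((\vartheta_m,\vartheta'_m)\in\Theta_{\varphi_{\kappa,m}}\) for
  \(1\le m\le t\), we transport this formula to \(I^t\times I^t\) along the
  injections \(\prod_m\vartheta_m\) and \(\prod_m\vartheta'_m\).

  Fix \(\kappa\in\Ind\) and \(c\in\Col\).  As the pairs
  \((\vartheta_m,\vartheta'_m)\) vary, the images of the cells of
  colour~\(c\) run exactly once through the block over \(\Phi(\kappa,c)\),
  by Lemma~\ref{lem:lifting}.  These blocks are distinct by
  Proposition~\ref{pro:labels}(1).  So the transported partial formulas live
  on disjoint sets of cells.  We add them up, and we add one square for each
  cell that is not yet covered.  The result is a
  formula~\eqref{eq:formula} over~\(\Z\) with \(r=s=n\).

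  The block over \(\Phi(\kappa,c)\) contributes one square for every
  \(\abs{U_c}\) cells.  If \(c\) is principal, then \(\abs{U_c}\ge2^{20t}\).
  Every other block contributes at most one square per cell.  These other
  blocks contain at most \(e^{-\eta t/3}n^2\) cells by
  Proposition~\ref{pro:labels}(2).  Hence
  \begin{equation}
    \label{eq:special_sizes}
    \frac{n*_\Z n}{n^2}\le2^{-20t}+e^{-\eta t/3}\le2e^{-\eta t/3}
    \qquad\text{for }n=\abs{I}^t.
  \end{equation}

  Put \(\varepsilon\defeq\eta/(6\ln\abs{I})\) and
  \(k\defeq\min(r,s)\).  If \(k<\abs{I}\), then \(k^\varepsilon\le8\), and
  the bound \(r*_\Z s\le rs\) suffices.  Otherwise, let \(t\) be maximal
  with \(\abs{I}^t\le k\).  Then \(t\ge\ln k/(2\ln\abs{I})\), so that
  \(e^{-\eta t/3}\le k^{-\varepsilon}\).  The claim follows from
  \eqref{eq:blocks} and~\eqref{eq:special_sizes}.
\end{proof}

The forms that we have constructed have coefficients \(0,\pm1\), and each
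monomial \(x_iy_j\) occurs in exactly one of them.  If we record this form
and the sign in position \((i,j)\), then we get a consistently signed
intercalate matrix.  Thus there are such \(n\times n\) matrices with at most
\(8n^{2-\varepsilon}\) distinct entries up to sign.  Changing the
coefficients gives the following consequence.

\begin{corollary}
  Every commutative unital ring~\(R\) satisfies
  \(n*_Rn\le8n^{2-\varepsilon}\).  In particular, there is a bilinear map
  \(f\colon\R^n\times\R^n\to\R^N\) with \(N\le8n^{2-\varepsilon}\) and
  \(\lVert f(x,y)\rVert=\lVert x\rVert\,\lVert y\rVert\) for all
  \(x,y\in\R^n\).
\end{corollary}

\begin{proof}
  Apply the ring homomorphism \(\Z\to R\) to the identity from
  Theorem~\ref{the:main}.
\end{proof}

\end{document}
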